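\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[margin=2.4cm]{geometry}
\usepackage[bookmarksnumbered=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ep}{\epsilon}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\eu}{\,d\mathsf{eu}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\JK}{JK}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
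\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\title{Elliptic blowup relations on $\C^2$ and $\C^2/\Z_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the elliptic blowup relations conjectured by Gu, Haghighat, Klemm, Sun and Wang for the E-string, at every instanton number and in a general $\Omega$-background. We also prove their unity relations for the six-dimensional $Sp(N)$, $U(N)$ and $SO(N)$ theories with fundamental matter.

As applications, we show that the elliptic genus of $k$ E-strings is invariant under the Weyl group of $E_8$, and we obtain the blowup relations on $\C^2/\Z_2$ that quantize the bilinear form of the elliptic Painlev\'e equation.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background and main results.}
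In the Painlev\'e/gauge theory correspondence a tau function is a Fourier series of Nekrasov partition functions with $\ep_1+\ep_2=0$ \cite{GIL12}. For general $\ep_1,\ep_2$ such series are expected to solve quantized Painlev\'e equations \cite{BGM17}. This amounts to bilinear relations between partition functions in the two charts $(2\ep_1,\ep_2-\ep_1)$ and $(\ep_1-\ep_2,2\ep_2)$ of the resolution of $\C^2/\Z_2$. Shchechkin \cite{Sh20} called them $-2$ bilinear relations. For the pure 5d $SU(2)$ theory he deduced them from the Nakajima--Yoshioka blowup relations \cite{NY05}. Later work includes \cite{BST25} on the differential Painlev\'e equations and \cite{KW26} on the discrete ones.

Every equation in Sakai's classification \cite{Sa01} is a degeneration of a single one, the elliptic Painlev\'e equation of type $E_8^{(1)}$. On the gauge theory side it corresponds to the six-dimensional E-string theory. The $k$-instanton partition function $Z_k(m;\ep_1,\ep_2)$, $m\in\C^8$, of this theory is the elliptic genus of an $O(k)$ gauge theory \cite{KKLPV14}. Here the input of Shchechkin's method has itself been a conjecture. Following \cite{HSW17}, Gu, Haghighat, Klemm, Sun and Wang \cite{GHKSW19} proposed that for each root $\lambda$ of $E_8$
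\begin{multline}\label{eq:unity}
\sum_{k_1+k_2=k}\theta(\lambda\cdot m+\ep-k_1\ep_1-k_2\ep_2)\,
Z_{k_1}(m+\ep_1\lambda;\ep_1,\ep_2-\ep_1)\,Z_{k_2}(m+\ep_2\lambda;\ep_1-\ep_2,\ep_2)\\
=\theta(\lambda\cdot m+\ep)\,Z_k(m;\ep_1,\ep_2),
\end{multline}
where $\ep=\ep_1+\ep_2$ and $\theta$ is the odd Jacobi theta function. Besides these \emph{unity} relations they proposed the \emph{vanishing} relation
\begin{equation}\label{eq:vanishing}
\sum_{k_1+k_2=k}\theta(k_1\ep_1+k_2\ep_2)\,Z_{k_1}(m;\ep_1,\ep_2-\ep_1)\,Z_{k_2}(m;\ep_1-\ep_2,\ep_2)=0 .
\end{equation}
In \cite{GHKSW20} they extended the conjecture to 6d gauge theories with matter.

As far as we know, these relations have been checked only at low orders. The proofs of blowup relations in \cite{NY05,NY09,Zh26} and the residue calculus of \cite{FHK26} concern unitary groups in four or five dimensions, where one has smooth moduli spaces and sums over Young diagrams. Neither is available for the $O(k)$ theory. Even the $E_8$ symmetry of $Z_k$ is not visible in the definition; it was tested for small $k$ in \cite{KKLPV14}.

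We prove the following, for all $k$ and general $\ep_1,\ep_2$.
\begin{itemize}
\item The unity blowup relations hold for three infinite series of 6d theories: $Sp(N)$ with $2N+8$ flavours, $U(N)$ with $2N$ flavours and $SO(N)$ with $N-8$ flavours (Theorem~\ref{thm:main}). For the last two series we also get vanishing relations. The E-string is the case $Sp(0)$.
\item The E-string partition function is invariant under the Weyl group of $E_8$. It satisfies \eqref{eq:unity} for all $240$ roots, and it satisfies \eqref{eq:vanishing} (Theorem~\ref{thm:E8} and Proposition~\ref{prop:van}).
\item The E-string partition function satisfies $-2$ bilinear relations (Theorem~\ref{thm:-2}). Hence its Fourier series solve a quantum version \eqref{eq:quantum} of the Ohta--Ramani--Grammaticos bilinear form of the elliptic Painlev\'e equation.
\end{itemize}

\paragraph{Method.}
For $k=1$ and $\lambda=(-\frac12,\dots,-\frac12)$, relation \eqref{eq:unity} says that the residues of the elliptic function
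\[
\frac{\theta(2\phi+\lambda\cdot m+\ep)\prod_{f=1}^8\theta(\phi+m_f)}{\theta(2\phi+\ep_1)\,\theta(2\phi+\ep_2)\,\theta(-2\phi)}
\]
add up to zero. We extend this observation to all $k$ in three steps.
\begin{enumerate}
\item We write an elliptic genus as an integral of $K$-theoretic indices over the conjugacy classes of the gauge group, taken with respect to the Euler characteristic. This makes sense in the presence of strictly semistable points. The result does not depend on the stability condition, because each unstable stratum contributes the integral of a right-continuous function over a circle, which is zero.
\item We apply this to King's quiver for instantons on the blowup \cite{Ki89} and to its self-dual versions, due to Bryan and Sanders \cite{BS00}. Their gauge groups are general linear even for $Sp(N)$ and $SO(N)$ instantons, so a stability parameter exists. The theta function in the blowup relation is the factor that cancels the anomaly of this quiver.
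\item We localize for the two signs of the stability parameter and obtain the two sides of the relation.
\end{enumerate}
The idea of deriving blowup formulas from wall-crossing for King's quiver is due to Nakajima and Yoshioka \cite{NY08,NY09}. For generic stability parameters, chamber independence of elliptic genera is known from \cite{BEHT13}. Euler integration over conjugacy classes was used in \cite{GLM15} to define orbifold Euler characteristics. The passage from $\C^2$ to $\C^2/\Z_2$ is the convolution method of \cite{Sh20}, which goes back to a suggestion of Nakajima.

\paragraph{Content.}
Section~\ref{sec:Nek} defines the partition functions and states the blowup relations. Section~\ref{sec:proof} proves them. Section~\ref{sec:appl} treats the E-string: the $E_8$ symmetry, the $-2$ bilinear relations, the vanishing relation and quantum tau functions. Section~\ref{sec:further} lists what remains open.

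\section{Nekrasov functions and elliptic blowup relations}\label{sec:Nek}

\subsection{6d Nekrasov partition functions}

\paragraph{Theta functions and characters.}
Let $\operatorname{Im}\tau>0$, $p=e^{2\pi i\tau}$ and $\Lambda=\Z+\tau\Z$. The odd function $\theta(u)=x^{-1/2}(x;p)_\infty(p/x;p)_\infty$, $x=e^{2\pi iu}$, satisfies
\begin{equation}\label{eq:qp}
\theta(u+\nu+\nu'\tau)=(-1)^{\nu+\nu'}e^{-2\pi i\nu'u-\pi i\nu'^2\tau}\theta(u),\qquad \nu,\nu'\in\Z .
\end{equation}
Let $\mathsf{Th}_2$ be the two-dimensional space of entire functions with the same quasi-periodicity as $\theta^2$.

A \emph{character} is a finite sum $U=\sum n_u\e^u$, $n_u\in\Z$, of formal symbols with $\e^u\e^v=\e^{u+v}$. Its weights $u$ are affine linear functions of the variables at hand. The substitution $\e^u\mapsto e^{2\pi iu}$ turns it into an ordinary character. We put $\overline U=\sum n_u\e^{-u}$ and $\psi U=\sum n_u\e^{2u}$, and we write $S^2_{\pm}U=\frac12(U^2\pm\psi U)$ for the symmetric and exterior squares. Further,
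\[
c(U)=\sum n_uu,\qquad Q(U)=\sum n_uu^2,\qquad \Theta(U)=\prod\theta(u)^{n_u}.
\]
\emph{If a weight $u$ is a constant lying in $\Lambda$, the factor $\theta(u)$ is replaced by $\lim_{v\to u}\theta(v)/(1-e^{2\pi iv})$.} Formula \eqref{eq:qp} remains true under this convention.

Suppose that a variable $\phi$ enters all weights with integer coefficients, and write $Q(U)=Q_2\phi^2+Q_1\phi+Q_0$. By \eqref{eq:qp}, the shift $\phi\mapsto\phi+\nu+\nu'\tau$ multiplies $\Theta(U)$ by
\begin{equation}\label{eq:shift}
(-1)^{Q_2(\nu+\nu')}\exp\big(-\pi i\nu'\,(Q_2(2\phi+\nu'\tau)+Q_1)\big).
\end{equation}
In particular, $\Theta(U)$ is elliptic in $\phi$ if $Q(U)$ does not depend on $\phi$.

\paragraph{Instanton partition functions.}
Put $q_i=\e^{\ep_i}$, $q=q_1q_2$ and $\ep=\ep_1+\ep_2$. Let $\GG$ be one of the groups in the table below. Let $a$ be an element of its Cartan subalgebra and $W=\sum_\alpha\e^{a_\alpha}$ the character of the defining representation; for $Sp(N)$ it has dimension $2N$. Put $M=\sum_{f=1}^{N_f}\e^{m_f}$. For $U(N)$ we impose the anomaly condition $c(M)+2c(W)=0$.

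The ADHM construction involves a group $H_k$ acting on $\cV=\C^k$, its Lie algebra $\fh_k$, and a module $X_k$:
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|l|}
\hline
$\GG$ & $N_f$ & $H_k$ & $\fh_k$ & $X_k$\\
\hline
$Sp(N)$, $N\ge0$ & $2N+8$ & $O(\cV)$ & $S^2_-\cV$ & $(q_1+q_2)S^2_+\cV+q^{1/2}\cV W$\\
$U(N)$, $N\ge1$ & $2N$ & $GL(\cV)$ & $\cV\overline{\cV}$ & $(q_1+q_2)\cV\overline{\cV}+q^{1/2}(\cV\overline W+W\overline{\cV})$\\
$SO(N)$, $N\ge8$ & $N-8$ & $Sp(\cV)$ & $S^2_+\cV$ & $(q_1+q_2)S^2_-\cV+q^{1/2}\cV W$\\
\hline
\end{tabular}
\end{center}
The tangent character is $T_k=X_k-(1+q)\fh_k$.

For $H_k=GL(\cV)$ put $\cV=\sum_{j=1}^{l}\e^{\phi_j}$ with $l=k$, and put $J=\varnothing$, $\mathsf w_J=k!$. In the other two cases put
\begin{equation}\label{eq:V}
\cV=\sum_{j=1}^l(\e^{\phi_j}+\e^{-\phi_j})+\sum_{\omega\in J}\e^\omega,\qquad 2l+|J|=k,\qquad \mathsf w_J=2^{l+|J|}\,l!\,.
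\end{equation}
For $O(\cV)$ the set $J$ runs over subsets of $\{0,\frac12,\frac\tau2,\frac{1+\tau}2\}$. For $Sp(\cV)$ it is empty. Define
\begin{equation}\label{eq:I}
I_{k,J}=e^{\pi ib_J\kappa}\,\Theta(M\cV-T_k),\qquad b_J=\big|J\cap\{\tfrac\tau2,\tfrac{1+\tau}2\}\big|,\qquad \kappa=c(M)-(N+2)\ep .
\end{equation}
The exponential occurs only for $\GG=Sp(N)$, where it turns the theta functions shifted by half-periods into $\theta_3$ and $\theta_4$. By \eqref{eq:shift}, $I_{k,J}$ is elliptic in each $\phi_j$. The partition function is
\begin{equation}\label{eq:Z}
Z_k(a,m;\ep_1,\ep_2)=\sum_J\frac1{\mathsf w_J}\sum_{\phi^*\in(\C/\Lambda)^l}\JK_{\phi^*,\eta}I_{k,J}.
\end{equation}
So $Z_0=1$, and for $SO(N)$ we have $Z_k=0$ when $k$ is odd.

Here $\JK$ is the Jeffrey--Kirwan residue \cite{BV99,SV04} for a generic $\eta\in\R^l$. The poles are those of $1/\Theta(X_k)$, and their charges are the $\phi$-linear parts of the weights of $X_k$. For a basis of charges $\rho_1,\dots,\rho_l$, the residue of $\prod_j(1-e^{2\pi i\rho_j(\phi)})^{-1}$ at $0$ is $1/|\det\rho|$ if $\eta$ lies in their positive cone, and $0$ otherwise. The parameters are generic. Every weight of $X_k$ contains $\ep_1$, $\ep_2$ or $\ep/2$, so the charges meeting at any point lie in an open half-space, as the definition requires.

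Up to normalization, \eqref{eq:Z} is the elliptic genus of \cite{KKLPV14,KKL15} for $Sp(N)$, of \cite{HKLV13} for $U(N)$, and of \cite{HKLV14} for $SO(N)$. It is a finite sum of products of theta functions and their derivatives, hence meromorphic in the parameters.

\subsection{Elliptic blowup relations}

The two charts of the blowup of $\C^2$ have parameters $(\ep_1,\ep_2-\ep_1)$ and $(\ep_1-\ep_2,\ep_2)$. Let $D=(1-q_1^{-1})(1-q_2^{-1})$, and let $D_1,D_2$ be the same expression in the two charts. For $n\in\Z$ put
\begin{equation}\label{eq:L}
L_n=\frac1D-\frac{q_1^n}{D_1}-\frac{q_2^n}{D_2}=
\begin{cases}
\sum_{s,t\ge1,\ s+t\le n}\ q_1^sq_2^t,& n\ge0,\\[2pt]
\sum_{s,t\ge0,\ s+t<-n}\ q_1^{-s}q_2^{-t},& n\le0.
\end{cases}
\end{equation}
Note that $q\overline{L_{-n}}=L_{n+1}$.

Now let $n=(n_\alpha)$ be a cocharacter of $\GG$, and let $\lambda\in\{\pm\frac12\}^{N_f}$. Define
\[
V^n_-=q^{-1/2}\sum_\alpha\e^{a_\alpha}L_{n_\alpha},\qquad
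V^n_+=q^{-1/2}\sum_\alpha\e^{a_\alpha}L_{n_\alpha+1},\qquad
R_n=\sum_{\text{roots }\gamma}\e^{\gamma(a)}L_{\gamma(n)},
\]
\[
\ell_n=\Theta\Big(\sum_f\e^{m_f}V^n_{\operatorname{sgn}\lambda_f}-R_n\Big),\qquad
\sigma_n=c(V^n_+)-c(V^n_-)=\sum_\alpha\big(n_\alpha a_\alpha+\tfrac12n_\alpha^2\ep\big).
\]
The factor $\ell_n$ is the usual one-loop blowup factor. A superscript $(i)$ means that $(\ep_1,\ep_2)$ are replaced by the parameters of the $i$-th chart, $a$ by $a+\ep_in$, and $m$ by $m+\ep_i\lambda$. We choose $\lambda$, an integer $r$, a point $z$ and a function $\vartheta$ as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
$\GG$ & $\lambda$ and $r$ & $z$ & $\vartheta$\\
\hline
$Sp(N)$ & an even number of $\lambda_f>0$;\ \ $r=0$ & $\lambda\cdot m+\frac{N+2}2\ep$ & $\theta$\\
$U(N)$ & $\sum_f\lambda_f=-2r$ & $\frac12\lambda\cdot m+\frac N4\ep$ & any element of $\mathsf{Th}_2$\\
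$SO(N)$ & any $\lambda$;\ \ $r=0$ & $\lambda\cdot m+\frac{N-4}4\ep$ & any of $\theta_1,\dots,\theta_4$\\
\hline
\end{tabular}
\end{center}

\begin{thm}\label{thm:main}
For every such choice and every $k\ge0$,
\begin{equation}\label{eq:main}
\sum_{n,k_1,k_2}\vartheta(z-\sigma_n-k_1\ep_1-k_2\ep_2)\;\ell_n\,Z^{(1)}_{k_1}Z^{(2)}_{k_2}=\delta_{r,0}\,\vartheta(z)\,Z_k .
\end{equation}
The sum is over cocharacters $n$ and integers $k_1,k_2\ge0$ such that $\sum_\alpha n_\alpha=r$ and $k_1+k_2+\frac12\sum_\alpha n_\alpha(n_\alpha-1)=k$. For $SO(N)$ the numbers $k_1,k_2$ are even.
\end{thm}

\begin{Remark}\label{rem:D}
Let $\GG=Sp(N)$. The change $m_f\mapsto-m_f$ multiplies $I_{k,J}$ by $-1$ if $0\in J$ and fixes it otherwise. The change $(m_f,\lambda_f)\mapsto(-m_f,-\lambda_f)$ multiplies $\ell_n$ by $(-1)^{\dim V^n_-}$, because $V^n_+=\overline{V^n_-}$. So $Z_k$ is invariant under the Weyl group of $D_{N_f}$, and it suffices to prove \eqref{eq:main} when all $\lambda_f=-\frac12$. For $Sp(N)$ we assume this throughout Section~\ref{sec:proof}.
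\end{Remark}

\section{Blowup relations from wall-crossing}\label{sec:proof}

\subsection{General scheme}\label{ssec:scheme}

Let $G$ be a product of general linear groups, of rank $l$ and with Weyl group $\cW$. Let $A$ be the torus with additive coordinates $\ep_1,\ep_2,a,m$. We pass to a finite cover of $A$ when fractional weights occur. Let $X$ be a $G\times A$-module on which some central cocharacter of $G\times A$ has only positive weights. For a rational character $\zeta$ of $G$, let $X_\zeta\subset X$ be the semistable locus. Our sign convention is that, for a torus, a point is semistable if $\zeta$ lies in the cone spanned by the charges of its nonzero coordinates.

A virtual character $\cE$ of $G\times A$ defines a class on the stack $X_\zeta/G$. Its $A$-equivariant Euler characteristic $\chi(X_\zeta/G,\cE)$ is a rational function on $A$. We evaluate characters of sheaves at the inverse group element and suppress the dependence on $A$. Thus, when the weights of $A$ in $X$ have modulus less than $1$,
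\begin{equation}\label{eq:Molien}
\chi(X/G,\cE)=\int\frac{\cE(h)\,dh}{\det(1-h\,|\,X)},
\end{equation}
where $dh$ is the Haar probability measure of a maximal compact subgroup.

Consider a $\cW$-invariant function
\[
I(\phi)=f(\phi)\,\Theta(\fg-X),\qquad\phi\in\C^l,
\]
where $f$ is a product of holomorphic theta functions. Assume that \emph{$I$ is elliptic in each $\phi_j$}. For $y\in\R^l$ put $g=e^{2\pi iy}$ and $h=e^{2\pi i\phi}$, and denote fixed loci and centralizers by superscripts. Set
\begin{equation}\label{eq:Eg}
\cE_g(h)=I(\phi+\tau y)\,\frac{\det(1-h\,|\,X^g)}{\det{}'(1-h\,|\,\fg^g)},
\end{equation}
where $\det'$ omits the factors that vanish identically.

The denominators left in \eqref{eq:Eg} are of the form $1-p^st$, with $t$ a monomial and $s$ a nonzero real number. We expand $\cE_g$ in increasing real powers of $p$. Only finitely many monomials occur below any given power. By ellipticity $\cE_g$ depends only on $g$, so it is invariant under the stabilizer $\cW^g$, which is the Weyl group of $G^g$. Its coefficients are therefore linear combinations of characters of $G^g\times A$, and we can put
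\[
\cI_\zeta(g)=\chi(X^g_\zeta/G^g,\cE_g).
\]
Semistability in $X^g$ is taken with respect to $G^g$.

The function $\cI_\zeta(g)$ is constant on each face of the arrangement $\{\rho(y)\in\Z\}$, where $\rho$ runs over the roots and the charges of $X$. Indeed, moving $y$ by $\delta$ within a face replaces $h$ by $p^\delta h$ in every term of the expansion. The element $\delta$ is central in $\fg^g$ and acts trivially on $X^g$. So only terms of $\delta$-weight zero contribute, and these do not change.

A function $\varphi$ that is constant on the cells of a finite semialgebraic cell decomposition has the \emph{Euler integral} $\int\varphi\eu=\sum_C(-1)^{\dim C}\varphi(C)$. This integral is independent of the decomposition and satisfies Fubini's theorem \cite{Vi88}. We define
\begin{equation}\label{eq:Izeta}
\cI_\zeta=\int_{(\R/\Z)^l/\cW}\cI_\zeta(g)\eu(g).
\end{equation}

\begin{prop}\label{prop:wall}
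The series $\cI_\zeta$ does not depend on $\zeta$.
\end{prop}

\begin{proof}
We recall the nonabelian localization formula. Identify characters with cocharacters by the standard scalar product. The Kempf--Ness strata of $X$ are indexed by those rational cocharacters $\beta$, modulo $\cW$, for which the $G^\beta$-semistable locus $X^\beta_{\zeta+\beta}$ is nonempty. There are finitely many of them \cite{Ho14}. Local cohomology along the strata gives \cite{Te00,TW09}
\begin{equation}\label{eq:NAL}
\chi(X/G,\cE)=\sum_{\beta\bmod\cW}\chi\big(X^\beta_{\zeta+\beta}/G^\beta,\ \cE\,\mathcal N_\beta\big),\qquad
\mathcal N_\beta=\frac{\det(1-h\,|\,\fg/\fg^\beta)}{\det(1-h\,|\,X/X^\beta)} .
\end{equation}
Here $\mathcal N_\beta$ is expanded in monomials of increasing $\beta$-weight. Only the finitely many terms of $\cE\mathcal N_\beta$ of $\beta$-weight zero contribute.

Apply \eqref{eq:NAL} to $(G^g,X^g)$ and to each coefficient of $\cE_g$. Call the resulting terms $\mathcal J(g,\beta)$. Then $\mathcal J(g,0)=\cI_\zeta(g)$, and each $\mathcal J(\,\cdot\,,\beta)$ is constant on faces by the argument above. Integrating over pairs $(g,\beta)$ modulo $\cW$, we get
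\begin{equation}\label{eq:diff}
\cI_0-\cI_\zeta=\sum_{\beta\ne0\bmod\cW}\ \frac1{|\cW^\beta|}\int_{(\R/\Z)^l}|\cW^{g,\beta}|\;\mathcal J(g,\beta)\eu(g).
\end{equation}

Fix $\beta\ne0$ and fibre the torus $(\R/\Z)^l$ into the circles $y+\R\beta$. Along such a circle $X^{g,\beta}$, $G^{g,\beta}$ and $\cW^{g,\beta}$ do not change, so neither does the stack on which $\mathcal J(g,\beta)$ is computed. The class $\cE_g\mathcal N_\beta$ is an expansion of
\[
I(\phi+\tau y)\,\frac{\det(1-h\,|\,X^{g,\beta})}{\det{}'(1-h\,|\,\fg^{g,\beta})}.
\]
In it a factor $(1-p^st)^{-1}$ is expanded in positive powers of $p^st$ if $s>0$, or if $s=0$ and $t$ has positive $\beta$-weight. Otherwise it is expanded in negative powers. This is exactly the rule that applies at $y+\varepsilon\beta$ for small $\varepsilon>0$. The two expansions thus consist of the same monomials, and those of $\beta$-weight zero carry the same power of $p$.

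Hence on each circle the integrand of \eqref{eq:diff} is piecewise constant and continuous from the right. Each point of discontinuity cancels the open interval that follows it, so the Euler integral over the circle is zero. By Fubini's theorem \eqref{eq:diff} vanishes.
\end{proof}

When $G$ is a torus, we also allow the weights of $X$ to contain half-periods. Then $X^g$ denotes the span of the weight vectors for which $\phi\mapsto\phi+\tau y$ makes the coefficient of $\tau$ an integer. The proof above is unchanged. For a torus we write $\CT_yI$ for $\cI_0(g)$. By \eqref{eq:Molien} it is the constant term in $h$ of the expanded function $I(\phi+\tau y)$.

\begin{prop}\label{prop:JK}
The expansion of $Z_k$ in powers of $p$ is
\begin{equation}\label{eq:ZEuler}
Z_k=\sum_J\frac1{\mathsf w_J}\int_{(\R/\Z)^l}\CT_yI_{k,J}\eu(y).
\end{equation}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:wall} to the torus $G=(\C^\times)^l$ with $X=X_k$, $I=I_{k,J}$ and $\zeta=\eta$. Since $\eta$ is generic, $X^g_\eta$ is empty unless the charges of $X^g$ span $\R^l$. This happens for finitely many $g$, so $\cI_\eta$ is a finite sum.

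For such $g$ the stack $X^g_\eta/G$ is a toric orbifold. By localization and the Riemann--Roch theorem, $\chi(X^g_\eta/G,\cE)$ is a sum of integrals over compact toric orbifolds, indexed by the isolated intersection points of the poles of $\cE/\det(1-h\,|\,X^g)$. Each of these integrals is the Jeffrey--Kirwan residue at the corresponding point \cite{BV99,SV04}. As $y$ varies, these points, translated by $\tau y$, run once through the isolated intersections of the poles of $I_{k,J}$ in $(\C/\Lambda)^l$. For small $p$ the series $\cE_g$ converges near each of them. So $\cI_\eta$ is the inner sum in \eqref{eq:Z}.
\end{proof}

\subsection{The quiver of the blowup}

Let $V_-$ and $V_+$ be vector spaces of dimensions $k$ and $k+r$. (If $k+r<0$, both sides of \eqref{eq:main} are zero.) For $\GG=U(N)$ put $G=GL(V_-)\times GL(V_+)$, and let $X$ be the space of linear maps
\[
B_1,B_2\colon V_+\to V_-,\qquad d\colon V_-\to V_+,\qquad \ii\colon W\to V_-,\qquad \jj\colon V_+\to W .
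\]
The torus $A$ acts on $W$ and also scales these five maps with weights $q_1,q_2,1,q^{1/2},q^{1/2}$. We have the equivariant map
\[
\mu=B_1dB_2-B_2dB_1+\ii\jj\colon\ X\to F=q\Hom(V_+,V_-).
\]
The character $\widehat T=X-F-\fg$ equals
\begin{equation}\label{eq:TU}
\widehat T=(q_1+q_2-q)V_-\overline V_++V_+\overline V_-+q^{1/2}(V_-\overline W+W\overline V_+)-V_-\overline V_--V_+\overline V_+ .
\end{equation}

For $Sp(N)$ put $\varsigma=1$, and for $SO(N)$ put $\varsigma=-1$. In these \emph{self-dual} cases we take $V_+=V_-^*$ and $G=GL(V_-)$. We require $B_1,B_2,d$ to be $\varsigma$-symmetric and $\jj$ to be adjoint to $\ii$. Then $\mu$ takes values in the space $F$ of $(-\varsigma)$-symmetric maps. The triple $(G,X,F)$ is the fixed part of the unitary triple under an involution given by transposition, and
\begin{equation}\label{eq:Tsd}
\widehat T=(q_1+q_2)S^2_\varsigma V_-+S^2_\varsigma V_++q^{1/2}V_-W-qS^2_{-\varsigma}V_--V_-V_+,\qquad V_+=\overline V_- .
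\end{equation}
In all cases the positivity assumption of Subsection~\ref{ssec:scheme} holds, since the centre of $G$ can be used to give $d$ a small positive weight.

Let $\phi$ be the coordinates on the Cartan subalgebra of $G$. Put
\begin{equation}\label{eq:Ihat}
\widehat I(\phi)=\vartheta(z-\sigma)\,\Theta(\widehat M-\widehat T),\qquad
\widehat M=\sum_f\e^{m_f}V_{\operatorname{sgn}\lambda_f},\qquad \sigma=c(V_+)-c(V_-).
\end{equation}

\begin{lemma}\label{lem:ell}
The function $\widehat I$ is elliptic in each $\phi_j$.
\end{lemma}

\begin{proof}
Use $Q(UU')=Q(U)\dim U'+2c(U)c(U')+Q(U')\dim U$ and $Q(\psi U)=4Q(U)$, and drop the terms independent of $\phi$. In the unitary and the self-dual cases respectively,
\begin{align*}
Q(\widehat T)&=(N+2r)Q(V_-)+(N-2r)Q(V_+)-2c(W)\,c(V_++V_-)+2\sigma^2-N\ep\sigma,\\
Q(\widehat T)&=(\dim W+8\varsigma)\,Q(V_-)+\sigma^2-\tfrac12(\dim W+4\varsigma)\,\ep\sigma .
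\end{align*}
By our conditions on $N_f$, $\lambda$ and $c(M)$, the expression $Q(\widehat M)$ is obtained from either line by replacing its last two terms with $2(\lambda\cdot m)\sigma$. Therefore $Q(\widehat T-\widehat M)$ equals $2(z-\sigma)^2$ in the first case and $(z-\sigma)^2$ in the second. By \eqref{eq:shift}, the lemma holds for $\vartheta=\theta^2$ and $\vartheta=\theta$ respectively. The other choices of $\vartheta$ change $\widehat I$ by an elliptic factor; for $SO(N)$ this uses $\sigma=-2\sum\phi_j$.
\end{proof}

We will restrict $\widehat I$ by means of the substitutions
\begin{equation}\label{eq:subst}
\text{(a)}\quad V_\pm=\cV,\qquad\qquad
\text{(b)}\quad V_\pm=V^n_\pm+q_1^{\pm1/2}\cV_1+q_2^{\pm1/2}\cV_2 .
\end{equation}
Here $\cV,\cV_1,\cV_2$ are as in Section~\ref{sec:Nek}, with data $(k,J)$, $(k_1,J_1)$, $(k_2,J_2)$. In the self-dual cases we substitute for $V_-$ and keep $V_+=\overline V_-$. This agrees with \eqref{eq:subst} modulo $\Lambda$.

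\begin{lemma}\label{lem:restr}
Under these substitutions $\widehat I$ becomes
\[
\text{\rm(a)}\quad\vartheta(z)\,I_{k,J},\qquad\qquad
\text{\rm(b)}\quad\vartheta(z-\sigma_n-k_1\ep_1-k_2\ep_2)\,\ell_n\,I^{(1)}_{k_1,J_1}I^{(2)}_{k_2,J_2}.
\]
\end{lemma}

\begin{proof}
First substitute \eqref{eq:subst} literally, for both $V_-$ and $V_+$. In case (a) we get $\widehat T=T_k$, $\widehat M=M\cV$ and $\sigma=0$. In case (b) the values of $\widehat M$ and $\sigma$ are the required ones, and we claim that
\begin{equation}\label{eq:split}
\widehat T=R_n+T^{(1)}_{k_1}+T^{(2)}_{k_2}.
\end{equation}
Put
\begin{equation}\label{eq:E}
E_1=W+q^{-1/2}(1-q_1)(q_2V_--V_+),\qquad E_2=W+q^{-1/2}(1-q_2)(q_1V_--V_+).
\end{equation}
In the unitary case, expanding the products shows that
\begin{equation}\label{eq:TE}
\widehat T=\frac{W\overline W}D-\frac{E_1\overline E_1}{D_1}-\frac{E_2\overline E_2}{D_2},\qquad
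T_k=\frac{W\overline W-E\overline E}D,\quad E=W-q^{1/2}D\cV .
\end{equation}
By \eqref{eq:L} we have $q^{-1}(1-q_1)(q_2L_n-L_{n+1})=q_1^n-1$. So substitution (b) turns $E_i$ into $E^{(i)}$, formed with $\cV_i$, and \eqref{eq:split} follows.

In the self-dual cases, $\widehat T$ and $T_k$ are halves of the unitary expressions with $\overline V_\pm$, $\overline{\cV}$ replaced by $V_\mp$, $\cV$, plus the terms
\[
\tfrac\varsigma2\big((q_1+q_2+q)\,\psi V_-+\psi V_+\big)\qquad\text{and}\qquad\tfrac\varsigma2(1+q_1)(1+q_2)\,\psi\cV .
\]
Now \eqref{eq:split} follows from the unitary case and the identity $(q_1+q_2+q)\psi L_n+\psi L_{n+1}=qL_{2n}$, another consequence of \eqref{eq:L}.

This proves the lemma unless $\GG=Sp(N)$. In that case the literal substitution gives the stated expressions without the exponentials in \eqref{eq:I}. To reach $V_+=\overline V_-$ we must replace, for each $\omega\in J_i$, the weight $\ep_i/2+\omega$ of $V_+$ by $\ep_i/2-\omega$. Treat the weights of $V_+$ as independent variables. Since all $\lambda_f=-\frac12$, they enter $\widehat I$ only through $\Theta(U)$ with $U=V_-V_+-S^2_+V_++\e^{z-\sigma}$. Up to terms without $V_+$,
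\[
Q(U)=-2Q(V_+)-2z\,c(V_+).
\]
Write $2\omega=\nu+\nu'\tau$. By \eqref{eq:shift} the replacement multiplies $\widehat I$ by $\exp(-2\pi i\nu'(z+\ep_i))$. Since $\kappa^{(i)}=-2(z+\ep_i)$, the product of these factors is the missing exponential. Case (a) is the same, with $\ep_i$ replaced by $0$ and $\kappa=-2z$.
\end{proof}

\subsection{Fixed points}

Let $\zeta_\pm=(\det V_-/\det V_+)^{\pm1}$. A point of $(\mu^{-1}(0)\cap X_\zeta)\git G$ is represented by a polystable point $x$, that is, one whose orbit is closed in $X_\zeta$. Let $H_x$ be its stabilizer. Let $X_x$ and $F_x$ be the middle and the last cohomology of the tangent complex $\fg\to X\to F$ at $x$. If the orbit is $A$-invariant, we let $A$ act on $V_\pm$ so that it fixes $x$. The unitary case of the next lemma is essentially contained in \cite{Ki89,NY08}. We include a proof.

\begin{lemma}\label{lem:fixed}
The $A$-fixed points of $(\mu^{-1}(0)\cap X_\zeta)\git G$ are the following.

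(a) For $\zeta=\zeta_-$ there are none if $r\ne0$, or if $\GG=SO(N)$ and $k$ is odd. Otherwise there is exactly one. For it $V_\pm$ are given by \eqref{eq:subst}(a), and $H_x=H_k$, $X_x=X_k$, $F_x=q\fh_k$.

(b) For $\zeta=\zeta_+$ there is exactly one for each triple $(n,k_1,k_2)$ in \eqref{eq:main}. For it $V_\pm$ are given by \eqref{eq:subst}(b), and
\[
H_x=H_{k_1}\times H_{k_2},\qquad X_x=R_n+X^{(1)}_{k_1}+X^{(2)}_{k_2},\qquad F_x=q_2\fh_{k_1}+q_1\fh_{k_2}.
\]
\end{lemma}

\begin{proof}
Consider first the unitary quiver, assuming only that the weights $a_\alpha$ are distinct. We call solutions of $\mu=0$ modules. A submodule is a pair of subspaces $S_\pm\subset V_\pm$ preserved by $B_1,B_2,d$. By \cite{Ki94}, a module is $\zeta_+$-semistable if and only if its submodules satisfy
\begin{equation}\label{eq:stab}
\dim S_-\ge\dim S_+\ \text{ when }\jj S_+=0,\qquad\codim S_+\ge\codim S_-\ \text{ when }\ii W\subset S_- .
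\end{equation}
A framed module is stable if the first inequality is strict for $S\ne0$ and the second for $S\ne V$. An unframed module ($W=0$, $\dim V_-=\dim V_+$) is stable if they are strict for $0\ne S\ne V$. Polystable modules are direct sums of one framed stable module and some unframed stable ones.

For $\zeta_-$ the inequalities are reversed. The submodules $(\ker d,0)$ and $(V_-,\im d)$ then show that $d$ is invertible. Conversely, $\det d$ is a semi-invariant. Fixing $d$ reduces $(G,X,F)$ to $(H_k,X_k,q\fh_k)$, and the origin is the only $A$-fixed point of $X_k\git H_k$. This gives (a). We turn to (b).

\emph{Unframed stable modules.} The pairs $(B_sd,dB_s)$, $s=1,2$, are endomorphisms, hence scalars. If one of them is nonzero, then $d$ is invertible and both $B_s$ are multiples of $d^{-1}$. If both vanish, then $(0,\im d)$ is a submodule, so $d=0$. In either case some nontrivial combination of $B_1,B_2$ kills a vector of $V_+$, and this vector generates a submodule with $\dim S_-\le\dim S_+=1$. By stability $\dim V_\pm=1$ and $(B_1,B_2)\neq0$. The $A$-fixed modules of this kind are $P_1$ and $P_2$, where the only nonzero map in $P_s$ is $B_s$. The characters of $P_s$ are $V_\pm=q_s^{\pm1/2}$.

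\emph{A vanishing statement.} Let $C(\MM,\MM')$ be the block of the tangent complex at $\MM\oplus\MM'$ that consists of maps from $\MM$ to $\MM'$. Suppose that each of $\MM,\MM'$ is a framed stable module or one of $P_1,P_2$, and that they are not the same $P_s$. We claim that $C(\MM,\MM')$ has only middle cohomology.

An element of $H^0$ is a homomorphism $\xi$ with $\xi\ii=0$ and $\jj'\xi=0$. Both inequalities \eqref{eq:stab}, applied to its image and its kernel, must be equalities. If $\xi\ne0$, this forces the modules to be unframed and isomorphic, which we excluded.

An element of the dual of $H^2$ is a map $\xi\colon V'_-\to V_+$ with
\[
dB_s\xi=\xi B'_sd',\qquad B_2\xi B_1'=B_1\xi B_2',\qquad\jj\xi=0,\qquad\xi\ii'=0 .
\]
It gives the submodule $S_+=\im\xi$, $S_-=B_1S_++B_2S_+$ of $\MM$, and the submodule $S'_-=\ker\xi$, $S'_+=\ker\xi B_1'\cap\ker\xi B_2'$ of $\MM'$. By \eqref{eq:stab}, both $\dim S_-$ and $\codim S'_+$ are at least $\rk\xi$. They are the ranks of the two maps in the complex
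\[
V'_+\xrightarrow{\ (\xi B_1',\,\xi B_2')\ }S_+\oplus S_+\xrightarrow{\ (B_2,\,-B_1)\ }V_- ,
\]
so both equal $\rk\xi$. If $\xi\ne0$, both modules are therefore unframed. But for $\{\MM,\MM'\}=\{P_1,P_2\}$ the relation $B_2\xi B_1'=B_1\xi B_2'$ gives $\xi=0$. The claim follows.

\emph{Framed stable modules.} Such a module has no nontrivial automorphisms. If its orbit is $A$-invariant, then $A$ acts on $V_\pm$, and the module splits according to the weights $a_\alpha$ into stable modules with $\dim W=1$. Conversely, such direct sums are stable. So let $W=\C$.

Let $\mathfrak m=(x_1,x_2)\subset\C[x_1,x_2]$. For $n<0$ define $\MM_n$ by
\[
V_-=\C[x_1,x_2]/\mathfrak m^{-n},\quad V_+=\C[x_1,x_2]/\mathfrak m^{-n-1},\quad B_s=x_s,\quad\ii(1)=1,\quad\jj=0,
\]
with $d$ the projection. This module is generated by $\ii W$, and every nontrivial combination of $B_1,B_2$ is injective. Hence it is stable. Let $\MM_{-n}$ be its transpose, and let $\MM_0$ have $V_\pm=0$. The characters of $\MM_n$ are $V_-=q^{-1/2}L_n$ and $V_+=q^{-1/2}L_{n+1}$.

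Let $\MM$ be any $A$-fixed stable module with $W=\C$. By \eqref{eq:TE} and the vanishing statement, $E_s$ is, up to a monomial, the character of $H^1C(P_s,\MM)$. It has dimension one, so it is a monomial. By \eqref{eq:E} it equals $q_s^n$ with $n=\dim V_+-\dim V_-$. Then \eqref{eq:TE} shows that $H^1C(\MM,\MM_n)$ has character $L_0=0$. Hence the cocycle whose only nonzero components are $\ii'$ and $-\jj$ is a coboundary. This means that there is a homomorphism $\MM\to\MM_n$ equal to the identity on $W$. By stability it is an isomorphism.

Thus the fixed polystable modules are
\begin{equation}\label{eq:poly}
\bigoplus_\alpha\MM_{n_\alpha}\ \oplus\ P_1\otimes\cV_1\ \oplus\ P_2\otimes\cV_2 .
\end{equation}
The cohomology groups of $C(P_1,P_1)$ have characters $1$, $q_1+q_2/q_1$ and $q_2$, and similarly for $P_2$. All other blocks have only middle cohomology, which is then determined by \eqref{eq:split}. This proves (b) for $U(N)$.

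\emph{Self-dual cases.} We use Luna's criterion \cite{Lu75}: a point fixed by a reductive group $\Gamma$ of automorphisms is polystable for $G^\Gamma$ if and only if it is polystable for $G$. In (a), $d$ is now a nondegenerate $\varsigma$-symmetric form, and we conclude as before.

In (b) we must equip \eqref{eq:poly} with a symmetric isomorphism to its transpose. On the framed summand an isomorphism exists exactly when $n$ is a cocharacter of $\GG$. It is then unique, hence symmetric. On $P_s\otimes\cV_s$ it is a nondegenerate $\varsigma$-symmetric form on $\cV_s$, which is unique up to equivalence and has automorphism group $H_{k_s}$. The tangent complex is the invariant part of the unitary one. This gives $F_x$, and $X_x$ again follows from \eqref{eq:split}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Lemma~\ref{lem:ell} we can form the integrals \eqref{eq:Izeta} for $I=\widehat I$, and $\cI_{\zeta_+}=\cI_{\zeta_-}$ by Proposition~\ref{prop:wall}. We compute $\cI_\zeta$ for $\zeta=\zeta_\pm$.

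\emph{Step 1: localization for fixed $g$.} Since $\widehat I$ contains the factor $\Theta(F)$, we have $\cE_g=\det(1-h\,|\,F^g)\,\cE^\circ_g$, where the coefficients of $\cE^\circ_g$ are again characters. The first factor is the class of the Koszul complex of $\mu\colon X^g\to F^g$. Push the product forward to $X^g_\zeta\git G^g$. The resulting cohomology sheaves are supported on
\[
Y_g=(\mu^{-1}(0)\cap X^g_\zeta)\git G^g .
\]
By Luna's criterion, a point of $X^g$ is polystable for $G^g$ if and only if it is polystable for $G$. The $G^g$-orbits in $(Gx)^g$ correspond to the conjugacy classes of $H_x$ that lie in the $G$-class of $g$. There are finitely many such classes. So the $A$-fixed points of $Y_g$ are the pairs $(x,[g'])$, where $x$ is one of the points of Lemma~\ref{lem:fixed} and $[g']$ is such a class.

By the localization theorem \cite{BFQ79,Th92}, $\cI_\zeta(g)$ is the sum of local characters at these isolated fixed points. Recall that the local character of a sheaf depends only on its completed stalk. One chooses eigenfunctions $u_j$ with nontrivial weights $t_j$ such that the stalk is finite over $\C[[u]]$, and divides the character of its derived fibre at $u=0$ by $\prod_j(1-t_j)$.

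\emph{Step 2: the local character.} After conjugation we may assume $g'=g$. Luna's slice theorem \cite{Lu73} replaces $(G^g,X^g)$ near $x$ by the group $H^g_x$ acting on the normal space $X^g/\fg^gx$. Choose $H^g_x\times A$-invariant splittings
\[
X^g/\fg^gx=X^g_x\oplus N',\qquad F^g=F^g_x\oplus N',
\]
in which $d\mu$ is the identity on $N'$. Taking the $N'$-component of $\mu$ as a new coordinate is an equivariant change of variables, \'etale at the origin. It reduces our complex to the Koszul complex of a formal map $X^g_x\to F^g_x$.

By Lemma~\ref{lem:fixed}, the origin is the only $A$-fixed point of $X^g_x\git H^g_x$. So each term of this complex has a local character, and the total is
\begin{equation}\label{eq:local}
\int\cE^\circ_g(h)\,\frac{\det(1-h\,|\,F^g_x)}{\det(1-h\,|\,X^g_x)}\,dh .
\end{equation}
The integral is over a maximal compact subgroup of $H^g_x$, and $A$ acts on $V_\pm$ by \eqref{eq:subst}. In case (b), the two factors of $H^g_x$ act on separate summands of $X^g_x$. Each of the two integrations is performed as in \eqref{eq:Molien}, in its own domain of parameters, and continued as a rational function.

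\emph{Step 3: integration over $g$.} By Fubini's theorem, $\cI_\zeta$ is the sum over $x$ of the Euler integrals of \eqref{eq:local} over the conjugacy classes of the compact form of $H_x$. We now apply Weyl's integration formula to \eqref{eq:local}.

The centralizer of an element of the compact group $O(k)$ is a product of two orthogonal groups and several unitary groups. In Weyl's formula for $O(k')$, the eigenvalues are $l'$ mutually inverse pairs together with a subset $J'\subset\{1,-1\}$. One sums over $J'$ with density
\[
\det{}'(1-h\,|\,\mathfrak o(k'))\big/\big(2^{l'+|J'|}\,l'!\big).
\]
The subsets for the two orthogonal factors combine into a set $J$ of half-periods. The product of all numerical factors is $\mathsf w_J^{-1}$ times the number of points $y\in(\R/\Z)^l$ that represent the given class. For the unitary and symplectic groups the same holds with $J=\varnothing$.

As representations of $H_x\times A$ we have $X_x-F_x-\fh_x=X-F-\fg$. So the Weyl density and the two determinants in \eqref{eq:local} restore all the factors that were removed from $\widehat I$ to form $\cE^\circ_g$, except for those that vanish identically. Omitting the latter is our convention for $\theta$ at lattice points. The integrand is therefore the restriction of $\widehat I$ computed in Lemma~\ref{lem:restr}. Its poles are expanded as in $\CT_y$, because $X_x$ consists of the ADHM modules and the summand $R_n$, on which $H_x$ acts trivially.

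Comparing with \eqref{eq:ZEuler}, we see that $\cI_{\zeta_-}$ is the $p$-expansion of the right side of \eqref{eq:main}, and $\cI_{\zeta_+}$ is that of the left side. For generic parameters both expansions converge for small $p$. This proves the identity of meromorphic functions.\qed

\section{Applications}\label{sec:appl}

From now on $\GG=Sp(0)$. We realize the $E_8$ lattice as the span of the $128$ \emph{spinor roots}, the vectors in $\{\pm\frac12\}^8$ with an even number of positive entries. Theorem~\ref{thm:main} gives \eqref{eq:unity} for these roots. Put $\lambda_0=(\frac12,\dots,\frac12)$.

\subsection{The $E_8$ symmetry}

\begin{lemma}\label{lem:theta}
The function $Z_k$ is entire in $m$. For $\nu,\nu'$ in the $E_8$ lattice,
\begin{equation}\label{eq:level}
Z_k(m+\nu+\tau\nu')=e^{-\pi ik(2\nu'\cdot m+\tau\nu'\cdot\nu')}Z_k(m).
\end{equation}
\end{lemma}

\begin{proof}
The masses occur only in the numerator of \eqref{eq:I}, so $Z_k$ is entire. Let $u_1,\dots,u_k$ be the weights of $\cV$, and write $u=x(u)+\tau y(u)$ with real $x(u),y(u)$. Then $I_{k,J}=\prod_{s<t}S(u_s+u_t)\prod_sw(u_s)$, where
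\[
S(u)=\frac{\theta(u)\theta(u+\ep)}{\theta(u+\ep_1)\theta(u+\ep_2)},\qquad
w(u)=e^{2\pi i\kappa y(u)}\frac{\prod_f\theta(u+m_f)}{\theta(2u+\ep_1)\theta(2u+\ep_2)} .
\]
Both functions are $\Lambda$-periodic. For $\omega=\frac12$ or $\frac\tau2$, the substitution $u_s\mapsto u_s-\omega$, $m_f\mapsto m_f+\omega$ permutes the sets $J$ and preserves poles and charges. It multiplies $w(u)$ by $e^{8\pi iy(u)}$ in the first case and by $e^{-8\pi ix(u)}e^{-2\pi i(\lambda_0\cdot m+\tau)}$ in the second. Since $\sum_su_s\in\frac12\Lambda$, this proves \eqref{eq:level} for the shifts by $\lambda_0$ and $\tau\lambda_0$. By Remark~\ref{rem:D} the same holds for every spinor root, and these generate the lattice.
\end{proof}

\begin{thm}\label{thm:E8}
For every $k$, the function $Z_k(m;\ep_1,\ep_2)$ is invariant under the Weyl group of $E_8$. Consequently \eqref{eq:unity} holds for all $240$ roots.
\end{thm}

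\begin{proof}
By Remark~\ref{rem:D} it suffices to treat the reflection $s$ in $\lambda_0$. We use induction on $k$ and put $\Delta(m)=Z_k(sm)-Z_k(m)$. Let $\mathcal R$ consist of $\pm\lambda_0$ and the spinor roots orthogonal to $\lambda_0$. This set is preserved by $s$. For $\lambda\in\mathcal R$, subtract \eqref{eq:unity} at $(m,\lambda)$ from \eqref{eq:unity} at $(sm,s\lambda)$. The terms with $0<k_1<k$ cancel by induction.

Fix generic $\ep_1,\ep_2$ and rescale them by $\hbar$. Let $\Delta_0,\Delta_1,\Delta_2$ denote $\Delta$ on $\C^2$ and in the two charts. Then
\[
\Delta_0(m)=\sum_{i=1,2}\frac{\theta(\lambda\cdot m+\hbar\ep-k\hbar\ep_i)}{\theta(\lambda\cdot m+\hbar\ep)}\,\Delta_i(m+\hbar\ep_i\lambda),\qquad\lambda\in\mathcal R .
\]
Each $\Delta_i$ is a Laurent series in $\hbar$. Its coefficients are entire in $m$, are odd under $s$, and satisfy \eqref{eq:level}.

Suppose that $(\Delta_1,\Delta_2)\ne0$, and let $\hbar^e$ be the lowest power occurring in this pair. Put $\Phi_j=\ep_1^j\Delta_1+\ep_2^j\Delta_2$. Taylor expansion gives
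\begin{equation}\label{eq:Taylor}
\Delta_0-\Phi_0=\hbar\,\mathcal D'_\lambda\Phi_1+\tfrac12\hbar^2\,\mathcal D''_\lambda\Phi_2+O(\hbar^{e+3}),
\end{equation}
\[
\mathcal D'_\lambda=\partial_\lambda-k\frac{\theta'}\theta,\qquad
\mathcal D''_\lambda=\partial_\lambda^2-2k\frac{\theta'}\theta\,\partial_\lambda+k^2\frac{\theta''}\theta .
\]
Here $\partial_\lambda$ is the derivative along $\lambda$, and $\theta$ is evaluated at $\lambda\cdot m+\hbar\ep$. The left side of \eqref{eq:Taylor} does not depend on $\lambda$. In the rest of the proof the operators are taken at $\hbar=0$, where $\mathcal D'_{-\lambda}=-\mathcal D'_\lambda$ and $\mathcal D''_{-\lambda}=\mathcal D''_\lambda$. Let $f_1,f_2$ be the coefficients of $\hbar^e$ in $\Phi_1,\Phi_2$. They are not both zero.

The order $\hbar^{e+1}$ of \eqref{eq:Taylor} gives $\mathcal D'_\lambda f_1=0$ for all $\lambda\in\mathcal R$. Since $\theta'/\theta$ has a pole, $f_1$ vanishes on each hyperplane $\lambda\cdot m=0$. Choose $\lambda,\lambda'\in\mathcal R$ with $\lambda\cdot\lambda'=1$. On a generic line parallel to $\lambda$, the function $f_1$ solves a homogeneous linear equation of first order. It vanishes at the regular point where $\lambda'\cdot m=0$. So $f_1=0$, and $f_2\ne0$.

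Now average the order $\hbar^{e+2}$ of \eqref{eq:Taylor} over $\pm\lambda$. We find that $\mathcal D''_\lambda f_2$ does not depend on $\lambda\in\mathcal R$. Put $t=\lambda_0\cdot m$. As $f_2$ is odd under $s$, it vanishes along $t=0$ to some order $j\ge1$. For $\lambda\perp\lambda_0$ we have $\mathcal D''_\lambda f_2=O(t^j)$ at generic points of this hyperplane. On the other hand $\partial_{\lambda_0}=2\partial_t$, so
\[
\mathcal D''_{\lambda_0}t^j=4j(j-1-k)\,t^{j-2}+O(t^j).
\]
Hence $j=k+1$.

By \eqref{eq:level}, $f_2$ then vanishes to order $k+1$ on every hyperplane $t\in\Lambda$. On a generic line $m+u\lambda_0$ this gives at least $4(k+1)$ zeros $u\in\C/\Lambda$. But by \eqref{eq:level} there are exactly $2k$. This contradiction shows that $\Delta=0$.
\end{proof}

\subsection{Blowup relations on $\C^2/\Z_2$}

A \emph{frame} is an image of $\{\pm e_1,\dots,\pm e_8\}$ under the Weyl group of $E_8$. If $v,w$ are orthogonal vectors of a frame, then $w\pm v$ are roots. We write $\theta(x\pm y)=\theta(x+y)\theta(x-y)$ and $x_v=v\cdot m+\ep/2$. For a vector $v$ of a frame and $\vartheta\in\mathsf{Th}_2$ put
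\begin{multline}\label{eq:Zhat}
\widehat Z_k(v|\vartheta)=\sum_{k_1+k_2=k}\vartheta(x_v-k_1\ep_1-k_2\ep_2)\\
\times Z_{k_1}(m+2\ep_1v;2\ep_1,\ep_2-\ep_1)\,Z_{k_2}(m+2\ep_2v;\ep_1-\ep_2,2\ep_2).
\end{multline}

\begin{thm}\label{thm:-2}
For any three vectors $v_1,v_2,v_3$ of a frame, any $\vartheta\in\mathsf{Th}_2$ and any $k$,
\begin{equation}\label{eq:-2}
\theta(x_{v_2}\pm x_{v_3})\,\widehat Z_k(v_1|\vartheta)+\theta(x_{v_3}\pm x_{v_1})\,\widehat Z_k(v_2|\vartheta)+\theta(x_{v_1}\pm x_{v_2})\,\widehat Z_k(v_3|\vartheta)=0 .
\end{equation}
\end{thm}

\begin{proof}
As in \cite{Sh20}, we convolve with a third partition function. Put $\vartheta_\xi(u)=\theta(\xi\pm u)$. This function lies in $\mathsf{Th}_2$. For a vector $w$ of the frame define
\begin{equation}\label{eq:conv}
C_k(v,w)=\sum_{k_0+k'=k}Z_{k_0}(m+2\ep_1w;\ep,-2\ep_1)\;\widehat Z_{k'}\big(v\,\big|\,\vartheta_{x_w-k_0\ep-k'\ep_2}\big).
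\end{equation}
Written out, this is a sum over $k_0+k_1+k_2=k$ of three partition functions times
\begin{equation}\label{eq:twothetas}
\theta\big((w-v)\cdot m-k_0\ep-k_1(\ep_2-\ep_1)\big)\;\theta\big((w+v)\cdot m+\ep-(k_0+k_1)\ep-2k_2\ep_2\big).
\end{equation}

Let $v\perp w$. For fixed $k_0+k_1$, the sum with the first factor of \eqref{eq:twothetas} is the left side of \eqref{eq:unity} with parameters $(\ep,\ep_2-\ep_1)$, root $w-v$ and mass $m+\ep v+(\ep_1-\ep_2)w$. After we evaluate it, the remaining sum is the left side of \eqref{eq:unity} with parameters $(\ep,2\ep_2)$, root $w+v$ and mass $m-2\ep_2w$. By Theorem~\ref{thm:E8},
\begin{equation}\label{eq:convvalue}
C_k(v,w)=\theta(x_w\pm x_v)\,Z_k(m-2\ep_2w;\ep,2\ep_2).
\end{equation}

Let $c_1,c_2,c_3$ be the three coefficients in \eqref{eq:-2}, and let $B_k(\vartheta)$ be its left side. Weierstrass' identity states that $\sum_ic_i\,\theta(\xi\pm x_{v_i})=0$ for all $\xi$. So $\sum_ic_iC_k(v_i,w)=0$ whenever $w$ is orthogonal to $v_1,v_2,v_3$.

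Assume by induction that $B_{k'}=0$ for $k'<k$. Then only the term $k_0=0$ of \eqref{eq:conv} survives, and $B_k(\vartheta_{x_w-k\ep_2})=0$. There are at least five mutually orthogonal choices of $w$. For generic $m$, any two of them give a basis of $\mathsf{Th}_2$. Since $B_k$ is linear in $\vartheta$, it vanishes.
\end{proof}

Running the convolution backwards gives the last of the conjectured E-string relations.

\begin{prop}\label{prop:van}
The vanishing relation \eqref{eq:vanishing} holds for all $k$.
\end{prop}

\begin{proof}
Take $v_1,v_2,v_3$ mutually orthogonal and $w=v_3$. By Theorem~\ref{thm:-2}, $\sum_ic_iC_k(v_i,w)=0$. The first two terms cancel by \eqref{eq:convvalue}, so $C_k(w,w)=0$. Let $Y_k$ be the left side of \eqref{eq:vanishing} with mass $m+2\ep_1w$ and parameters $(\ep,\ep_2-\ep_1)$. By \eqref{eq:twothetas},
\[
0=-C_k(w,w)=\sum_{k'+k_2=k}\theta(2x_w-k'\ep-2k_2\ep_2)\,Y_{k'}\,Z_{k_2}(m+2\ep_2w;\ep_1-\ep_2,2\ep_2).
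\]
Hence $Y_k=0$ by induction on $k$.
\end{proof}

\subsection{Quantum tau functions}

Introduce a tensor modulus $\varphi$ and the full partition function
\[
\mathcal Z(\varphi,m;\ep_1,\ep_2)=\exp\Big(-\pi i\,\frac{\tau\varphi^2+\varphi\,m\cdot m}{\ep_1\ep_2}-\pi i\varphi\Big)\sum_{k\ge0}e^{-2\pi ik\varphi}Z_k(m;\ep_1,\ep_2).
\]
The sum is a formal series in $e^{-2\pi i\varphi}$. Following \cite{BGM17}, let $\mathsf s$ satisfy $\mathsf s\,f(\varphi)=f(\varphi+\ep)\,\mathsf s$, and put
\[
\mathcal T_1(m)=\sum_{n\in\Z}\mathcal Z(\varphi+2n\ep_1,m;2\ep_1,\ep_2-\ep_1)\,\mathsf s^n,\qquad
\mathcal T_2(m)=\sum_{n\in\Z}\mathsf s^n\,\mathcal Z(\varphi-2n\ep_2,m;\ep_1-\ep_2,2\ep_2).
\]

\begin{prop}
For any three vectors $v_1,v_2,v_3$ of a frame,
\begin{equation}\label{eq:quantum}
\sum_{\rm cyclic}\theta\big((v_2-v_3)\cdot m\big)\,\theta\big((v_2+v_3)\cdot m+\ep\big)\;\mathcal T_1(m+2\ep_1v_1)\,\mathcal T_2(m+2\ep_2v_1)=0 .
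\end{equation}
The identity holds coefficientwise in $\mathsf s$ and $e^{-2\pi i\varphi}$, and each coefficient is an absolutely convergent sum.
\end{prop}

\begin{proof}
With $\mathsf s$ moved to the right, the coefficient of $\mathsf s^j$ in $\mathcal T_1(m+2\ep_1v)\mathcal T_2(m+2\ep_2v)$ is
\[
\sum_{n\in\Z+j/2}\mathcal Z(\varphi'+2n\ep_1,m+2\ep_1v;2\ep_1,\ep_2-\ep_1)\,\mathcal Z(\varphi'+2n\ep_2,m+2\ep_2v;\ep_1-\ep_2,2\ep_2),
\]
where $\varphi'=\varphi+j\ep_1$. Since $v\cdot v=1$, the two exponential prefactors multiply to
\[
\exp\Big(-\pi i\,\frac{\tau\varphi'^2+\varphi'\,m\cdot m}{2\ep_1\ep_2}\Big)\;p^{n^2}e^{4\pi inx_v}.
\]
Up to a factor independent of $v$, the coefficient is therefore $\sum_ke^{-2\pi ik\varphi'}\widehat Z_k(v|\vartheta)$, with $\vartheta(u)=\sum_{n\in\Z+j/2}p^{n^2}e^{4\pi inu}\in\mathsf{Th}_2$. Now apply Theorem~\ref{thm:-2}.
\end{proof}

At $\ep=0$ the variables $\mathsf s$ and $\varphi$ commute, and \eqref{eq:quantum} takes the form of the bilinear equations of type $E_8$ for the elliptic Painlev\'e equation \cite{ORG01,No16}, with step $2\ep_1$. Thus $\ep$ plays the role of the Planck constant, as in \cite{BGM17}.

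\section{Further questions}\label{sec:further}

\begin{itemize}
\item For $Sp(N)$ with $N\ge1$ and for $SO(N)$, the conjectures of \cite{GHKSW20} include vanishing relations with gauge flux outside the cocharacter lattice. We have not proved them. The argument of Proposition~\ref{prop:van} may extend to these cases.
\item Bifundamental matter adds bosonic fields that violate the positivity assumption of Subsection~\ref{ssec:scheme}. Removing this assumption would open the way to 6d quivers, including the higher rank E-strings. Exceptional gauge groups need a different idea.
\item We worked with the gauge-theoretic definition of $Z_k$. Its comparison with refined stable pair invariants of the local rational elliptic surface, for which conjectures are formulated in \cite{Zh26}, is a separate problem.
\end{itemize}

\end{document}
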